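\documentclass{article}
\usepackage[title]{appendix}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[compact,small]{titlesec}
\usepackage{hyperref}

\titlelabel{\thetitle. }

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Mid}{\mathsf{Mid}}
\newcommand{\In}{\mathsf{In}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\Far}{\mathsf{Far}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}

\title{The Rayleigh gas on the line: recollisions, loss of memory\\ and the Bernoulli property}
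\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
The one-dimensional Rayleigh gas consists of a molecule of mass $M$ which moves on the whole line and collides elastically with the atoms, of mass 1, of an infinite ideal gas in thermal equilibrium. The molecule can meet slow atoms again after arbitrarily long times. We show that a stretch of its velocity record is nevertheless almost independent of the whole past after a waiting time proportional to the length of the stretch. Our main result follows from this: for every $M>1$ the gas, seen from the molecule, is a Bernoulli flow.
\end{abstract}

\section{Introduction}

A heavy particle in an ideal gas is the classical mechanical model of Brownian motion, and it has been studied rigorously since the 1960s. In the one-dimensional version, known as the Rayleigh gas, a molecule of mass $M$ moves on the line among infinitely many atoms of mass 1. The atoms collide elastically with the molecule and do not interact with each other. Only the initial condition is random.

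Harris \cite{Harris} and Spitzer \cite{Spitzer} obtain a Gaussian limit for the displacement in the solvable case $M=1$. Holley \cite{Holley} derives the Ornstein--Uhlenbeck process in a limit where $M\to\infty$. For a fixed mass, Sinai and Soloveichik \cite{SS} and Sz\'asz and T\'oth \cite{ST} prove that the variance of the displacement grows linearly, with bounds that do not depend on $M$. Surveys and open problems can be found in Sz\'asz and T\'oth \cite{STsurvey} and in B\'alint et al.\ \cite{BTT}.

The ergodic theory of such systems was developed in the 1980s. Goldstein, Lebowitz and Ravishankar \cite{GLR1,GLR2} confine the molecule by walls which the atoms can cross, and prove that the equilibrium dynamics is Bernoulli. Erd\H{o}s and Tuyen \cite{ET} do this in higher dimensions. Boldrighini et al.\ \cite{BPPSS} prove the Kolmogorov property for a heavy particle between a wall and a semi-infinite gas, and Boldrighini \cite{Bold} proves the Bernoulli property when a constant force acts on that particle.

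All these papers use a wall to localize the molecule. As far as we know, no counterpart has been published for the original model, with a free molecule on the whole line. It is not evident that the Bernoulli property should survive there. The molecule moves diffusively, and over a time $t$ the atoms with speed below $t^{-1/2}$ form an almost frozen scenery which it keeps revisiting. Kalikow \cite{Kalikow} showed that a simple random walk in a frozen scenery has the Kolmogorov property but is not Bernoulli.

Here we prove that \emph{the Rayleigh gas on the line is a Bernoulli flow for every $M>1$} (Theorem~\ref{main}). The proof has two parts. Firstly, we show that the past is almost independent of a stretch of the future which begins after a gap proportional to its length. Three observations lead to this.
\begin{itemize}
\item[(i)] Collisions act isometrically on the trajectories of the particles, so the past carries only polylogarithmic information about the next $n$ units of time.
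\item[(ii)] Two fast atoms can remove any atom near the molecule. Together with (i), this shows that a nearby atom has little influence on the remote future.
\item[(iii)] A very slow atom is reached only when the molecule is at a record position, which is a rare state. A persistence estimate shows that (ii) can still be used in such states.
\end{itemize}
Secondly, we prove that a proportional gap is enough for the Bernoulli property of any finite-valued stationary sequence.

Several ingredients have earlier sources. The balance equations behind (iii) are those of Sinai and Soloveichik \cite{SS}; we need them with stronger error bounds. Fast atoms are used to clear the neighbourhood of the molecule in \cite{GLR1}. The use of small entropy in (i) and (ii) is modelled on the entropy criterion of Kaimanovich and Vershik \cite{KV}, and the chain of moves in (ii) on Hopf's argument. The last step builds on the notion of an extremal process, due to Thouvenot, see \cite{OW}. For smooth maps, a different passage from mixing to the Bernoulli property is given by Dolgopyat et al.\ \cite{DKR}.

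The plan is the following. Section \ref{def} defines the model, and Section \ref{prel} contains basic bounds on the path of the molecule. The balance equations are proved in Section \ref{bal} and the persistence estimate in Section \ref{pers}. Section \ref{pred} gives the entropy bound and Section \ref{loc} the effect of local changes. These are combined in Section \ref{slow}, and the main theorem is deduced in Section \ref{bern}. There are two appendices; the second contains the general Bernoulli criterion.

\section{Definition and existence of the Rayleigh gas}
\label{def}

Fix $M>1$ and put $\alpha:=(M-1)/(M+1)\in(0,1)$. By a choice of units, the density and the temperature of the gas equal 1. We identify a particle with position $q$ and velocity $v$ at time 0 with the \emph{line} $z=(q,v)$, $z(t)=q+vt$. Let
$$
\nu(dz):=(2\pi)^{-1/2}e^{-v^2/2}\,dq\,dv .
$$
A \emph{state} is a pair $x=(V,\omega)$, where $V$ is the velocity of the molecule, placed at the origin, and $\omega$ is the set of lines of the atoms. Under the Gibbs measure $\mu$, $V$ is centred Gaussian with variance $1/M$ and $\omega$ is an independent Poisson process with intensity $\nu$. We write $\EE$ for the expectation and $x+z$ for the state with the additional atom $z$. The Mecke formula
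\begin{equation}\label{mecke}
\iint g(x+z,z)\,\nu(dz)\,\mu(dx)=\EE\sum_{z\in\omega}g(x,z),\qquad g\geq0,
\end{equation}
holds and characterizes the Poisson process, see \cite{LP}, Theorem 4.1.

When the molecule, moving on the line $\lambda$, meets an atom moving on the line $z$, they continue on
\begin{equation}\label{coll}
\lambda'=\alpha\lambda+(1-\alpha)z,\qquad z'=(1+\alpha)\lambda-\alpha z .
\end{equation}
For $\mu$-almost every state this defines the motion for all times, with finitely many collisions, all binary, in each bounded time interval. The state seen from the molecule at time $t$ is denoted by $S_tx$, and the flow $(S_t)$ preserves $\mu$. For these facts see \cite{SS,ST} and \cite{BTT}, Section 2. The measure $\mu$ is also invariant under spatial reflection and under reversal of all velocities.

Let $V_t$ be the velocity of the molecule and $Q_t:=\int_0^tV_s\,ds$. The graph of $Q$ is called the \emph{path}. If an interval contains 0, then adding or deleting atoms whose lines do not meet the path over this interval leaves the path there unchanged. We use this constantly. By \eqref{coll}, each jump of $V_t$ determines the incoming and the outgoing line of the atom involved.

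\begin{lemma}\label{speed}
The velocity of an atom on the right of the molecule is non-decreasing in time, and that of an atom on the left is non-increasing. Suppose that the molecule and all atoms which collide during $[0,t]$ have initial speed at most $u$. Then, during $[0,t]$, the molecule has speed at most $u$ and these atoms have speed at most $3u$.
\end{lemma}

\begin{proof}
At a collision with an atom on the right we have $v<V'<V$ and $v'=V'+V-v>v$. Hence $-u\leq v<V\leq u$ implies $|V'|\leq u$ and $|v'|\leq3u$. The left side is symmetric, and the claim follows by induction.
\end{proof}

\section{Preliminaries for the path of the molecule}
\label{prel}

From now on $n$ is a large integer, and
$$
L:=\log^2n,\qquad \varphi(t):=\log^2(n+|t|)\sqrt{1+|t|}.
$$
Constants $c,C$ may depend on $M$. A quantity is \emph{negligible}, written $O(n^{-\infty})$, if it is $O(n^{-p})$ for every $p$; a set is negligible if its measure is. By invariance, what holds for $x$ outside a negligible set holds simultaneously for $S_tx$ at polynomially many given times. By \eqref{mecke}, it also holds for $x+z$ outside a $\mu\otimes\nu$-negligible set, when $z$ ranges over a set of polynomial measure.

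A state is called \emph{regular} if
\begin{itemize}
\item[(R1)] $|V|\leq L$, and every atom with $|v|>L$ has $|q|>n^3|v|$,
\item[(R2)] $|Q_{s+t}-Q_s|\leq\varphi(t)$ for all $|s|\leq n^2$ and $t\in\R$.
\end{itemize}
By (R1) and Lemma \ref{speed}, during $[-n^2,n^2]$ the molecule has speed at most $L$ and the colliding atoms have speed at most $3L$.

\begin{lemma}\label{regular}
The states which are not regular form a negligible set.
\end{lemma}

\begin{proof}
For (R1) this is the Gaussian tail bound. Let $t\geq1$ be an integer, $N:=n+t$, $a:=\frac18\sqrt t\log^2N$ and $\kappa:=\sqrt{2/\pi}$. Assume (R1) with $N$ in place of $n$. If $Q$ reaches $a$ before time $t$, there is $r\in N^{-1}\Z\cap[0,t]$ with $Q_r\geq a-1$ and $\max_{[0,r]}Q\leq a$.

Every atom of $x$ with $q>0$ and $q+rv<a-1$ has then collided before $r$. The number of atoms of this kind is Poisson, with mean at least $(a-1+\kappa r)/2$. At time $r$ each of them moves on a line which has met the path, so in $S_rx$ it satisfies $0<q\leq1+rv^+$. The number of atoms of $S_rx$ with this property is Poisson with mean $1+\kappa r/2$. Thus one of two Poisson variables with means at most $a+t$ deviates from its mean by $a/5$. This has probability at most $\exp(-c\log^2N)$.

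Summing over $r$, over $t$ and over the integer starting times $|s|\leq n^2+1$, and using the two symmetries of $\mu$, we obtain (R2).
\end{proof}

We divide the lines into four sets. Let
$$
\Mid:=\big\{|q|\leq L^3\big(1+\min(|v|^{-1},n)\big)\big\},\qquad \Far:=\{|v|<1/n\}\setminus\Mid .
$$
Of the remaining lines, those with $qv<0$ form the set $\In$ and those with $qv>0$ the set $\Out$. Notice that $\nu(\Mid)\leq L^4$. A line of $\In\cup\Out$ satisfies, for $t\geq0$,
$$
|q|+|v|t\geq L^3+\max\big(2L^{3/2}\sqrt t,\;t/n\big)>\varphi(t)+1.
$$
Consequently, if $|Q_t|\leq\varphi(t)$, then
\begin{equation}\label{miss}
|z(t)-Q_t|>1\quad\text{for}\quad
\begin{cases}
z\in\In,& t\leq0,\\
z\in\Out,& t\geq0,\\
z\in\Far,& |t|\leq n^2.
\end{cases}
\end{equation}
So, in a regular state, only the atoms in $\Mid$ can collide both in the past and in the near future.

\section{Balance equations}
\label{bal}

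Put $g(v):=(\sgn v,v)\in\R^2$. Let $A_t(x)$ be the sum of $g(v)$ over the lines of $\omega$ which cross the origin during $[0,t]$, and let $D_t(x)$ be the same sum for $[-t,0]$. Both are centred compound Poisson processes, with covariance matrix
\begin{equation}\label{cov}
t\begin{pmatrix}\kappa&1\\1&2\kappa\end{pmatrix},\qquad\kappa=\sqrt{2/\pi}.
\end{equation}
For $s<t$ define also
$$
D_{s,t}:=(Q_t-Q_s)\,(1,\kappa)+\sum g(\text{velocity at time }t),
$$
where the sum is over the atoms which collide during $[s,t]$. This is a function of the velocity of the molecule on $[s,t]$, since the final lines of these atoms are the outgoing lines which do not meet the path again before $t$. Superscripts denote coordinates.

\begin{proposition}\label{balance}
Outside a negligible set, for all integers $0\leq s<t\leq2n$,
\begin{gather}
D_{s,t}=D_{t-s}(S_tx)+O\big(L^6(t-s)^{1/4}\big),\qquad D_{0,t}=D_{0,s}+D_{s,t}+O(L^6),\label{b1}\\
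2Q_t=A^1_t+D^1_{0,t}+O(L^6t^{1/4}),\qquad A^2_t=D^2_{0,t}+O(L^6t^{1/4}).\label{b2}
\end{gather}
\end{proposition}

\begin{proof}
Let $\omega^t$ be the set of lines of the atoms at time $t$. The lines of $\omega$, and likewise those of $\omega^t$, which meet the path over $[0,t]$ are in bijection with the atoms colliding during $[0,t]$.

Call a line exceptional if it belongs to $\Mid$ when seen from one of the points $(0,0)$ and $(t,Q_t)$. Outside a negligible set, $\omega$ and $\omega^t$ contain at most $L^5$ exceptional lines. To see this, widen $\Mid$ by 1 and take a union bound over the integer part of $Q_t$. By \eqref{miss}, any other line which meets the path is in $\In$ as seen from $(0,0)$ and in $\Out$ as seen from $(t,Q_t)$. In particular, it separates these two points.

Let $\Sigma(y)$ be the sum of $g(v)$ over the lines of $\omega$ which separate $(0,0)$ from $(t,y)$. For given $v$ their positions fill an interval of length $|vt-y|$, and hence
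$$
\EE\,\Sigma(y)=-y\,(1,\kappa)+O(y^2/t).
$$
The difference $\Sigma(y)-A_t$ involves only the lines with $z(t)$ between $0$ and $y$, a set of measure $|y|$. Apply Bernstein's inequality at integer $y$, and bound by $L$ the number of lines between consecutive integers. Outside a negligible set we get
$$
\Sigma(y)=A_t-y\,(1,\kappa)+O(L^2t^{1/4})\quad\text{for all }|y|\leq\varphi(t).
$$
The same argument applies to $\omega^t$, seen from $(t,Q_t)$. Summing over the atoms colliding during $[0,t]$, we therefore have
\begin{align*}
\sum g(\text{initial velocity})&=A_t-Q_t\,(1,\kappa)+O(L^6t^{1/4}),\\
\sum g(\text{final velocity})&=D_t(S_tx)-Q_t\,(1,\kappa)+O(L^6t^{1/4}).
\end{align*}
The second formula and stationarity give the first part of \eqref{b1}. The second part holds because an atom colliding during both $[0,s]$ and $[s,t]$ is in $\Mid$ at time $s$.

An atom never passes the molecule. So if neither of its two lines is exceptional, its initial and final velocities have opposite signs. This gives the first part of \eqref{b2}. The second part is the conservation of momentum.
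\end{proof}

Take $n=t$ in Proposition \ref{balance}, and use $\EE Q_t^8\leq Ct^8$ on the exceptional set and for bounded $t$. This gives $\EE Q_t^4\leq Ct^2$ for all $t>0$. Since $Q$ has stationary increments, Kolmogorov's chaining argument yields
\begin{equation}\label{moment}
\EE\max_{0\leq s\leq t}Q_s^4\leq Ct^2 .
\end{equation}

\section{Persistence}
\label{pers}

We now show that the atoms near the molecule can rarely force it to stay on one side of a slow line. It is essential below that the exponent $0.55$ is larger than $1/2$.

\begin{theorem}\label{persistence}
There is $c_0>0$ such that the following holds for large $n$ and $\sqrt n\leq t\leq2n$. Let
$$
P_t:=\big\{Q_s\leq L^8+L^2s/\sqrt t\ \text{ for all }0\leq s\leq t\big\},
$$
and let $E$ be an event which does not depend on the atoms in $\In\cap\{|q|>L^9\}$. Then
$$
\mu(E\cap P_t)\leq t^{-c_0}\mu(E)+t^{-0.55}.
$$
\end{theorem}

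\begin{proof}
Put $l_j:=16^j\lceil t^{0.1}\rceil$, $s_j:=l_1+\dots+l_j$ and $\delta:=t^{-0.01}$. Let $r$ be the largest index with $s_r\leq t^{0.9}$, so that $r\sim0.8\log t/\log16$. For $1\leq j\leq r$ define
$$
X_j:=\frac{Q_{s_j}-Q_{s_{j-1}}}{\sqrt{l_j}},\qquad
\mathbf A_j:=\frac{A_{s_j}-A_{s_{j-1}}}{\sqrt{l_j}},\qquad
\mathbf D_j:=\frac{D_{s_{j-1},s_j}}{\sqrt{l_j}}.
$$
All approximations in this proof hold outside a negligible set. By Proposition \ref{balance},
\begin{equation}\label{b3}
2X_j=\mathbf A_j^1+\mathbf D_j^1+O(\delta),\qquad\mathbf A_j^2=\mathbf D_j^2+O(\delta).
\end{equation}

We use the following theorem of Zaitsev \cite{Zaitsev}. A sum of $l$ independent copies of a centred vector with exponential moments can be coupled with a Gaussian vector of the same covariance, so that their distance exceeds $C\log l+y$ with probability at most $Ce^{-y/C}$.

In the definition of $\mathbf A_j$, replace the atoms outside $\In\cap\{|q|>L^9\}$ by an independent sample. This affects polylogarithmically many terms, and the new vectors are independent of each other and of $E$. Hence the $\mathbf A_j$ are within $\delta$ of independent Gaussian vectors which are independent of $E$.

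In the definition of $D_{l_j}(S_{s_j}x)$, replace the atoms of $S_{s_j}x$ outside $\Out$ by an independent sample. After division by $\sqrt{l_j}$ the result is within $o(\delta)$ of $\mathbf D_j$, by \eqref{b1}. It is independent of the part of $S_{s_j}x$ outside $\Out$, which by \eqref{miss} determines $\mathbf D_{j+1},\dots,\mathbf D_r$. Backward induction on $j$ shows that the $\mathbf D_j$, too, can be coupled within $\delta$ of independent Gaussian vectors. Nothing is claimed about the dependence between the two families.

In view of \eqref{cov}, write the two Gaussian families as
$$
\big(\sqrt\kappa\,(ap_j+b\xi_j),\sqrt{2\kappa}\,p_j\big)\quad\text{and}\quad
\big(\sqrt\kappa\,(ap'_j+b\xi'_j),\sqrt{2\kappa}\,p'_j\big),\qquad a^2=\frac\pi4,\quad b^2=1-\frac\pi4 .
$$
Here $(p,\xi)$ is a standard Gaussian vector in $\R^{2r}$, and so is $(p',\xi')$. From \eqref{b3},
$$
p'_j=p_j+O(\delta),\qquad 2X_j/\sqrt\kappa=2ap_j+b\xi_j+b\xi'_j+O(\delta).
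$$
On $P_t$ we have $\sum_{i\leq j}4^{i-j}X_i=Q_{s_j}/\sqrt{l_j}\leq\delta$ for each $j$. Multiply by $p_j^+$ and sum. With $\Theta_i:=\sum_{j\geq i}4^{i-j}p_j^+$ this gives
\begin{equation}\label{test}
\sum_i\Theta_i\,(2ap_i+b\xi_i+b\xi_i')\leq C\delta\sum_jp_j^+ .
\end{equation}

Let $G$ be the event that
$$
\sum\Theta_ip_i\geq0.495\,r,\qquad\sum\Theta_i\xi_i\geq-0.01\,r,\qquad\sum(p_i^+)^2\leq0.505\,r .
$$
The three sums have means $r/2$, $0$ and $r/2$, and are $C\sqrt r$-Lipschitz on the ball of radius $3\sqrt r$. By Gaussian concentration, $G^c$ has probability at most $t^{-c_0}$ for some $c_0>0$. Moreover, $G$ is independent of $E$.

On $G$ we have $\sum\Theta_i^2\leq\frac{16}9\sum(p_i^+)^2\leq0.898\,r$. Since $2a/b>3.82$, inequality \eqref{test} gives $\sum\Theta_i\xi_i'\leq-1.88\,r$ on $G\cap P_t$. Define $\Theta'$ from $p'$ in the same way. Then, on $G\cap P_t$,
$$
\sum(\Theta'_i)^2\leq0.9\,r,\qquad\sum\Theta'_i\xi'_i\leq-1.87\,r .
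$$
As $\xi'$ is independent of $\Theta'$, this has probability at most $\exp(-1.87^2r/1.8)\leq t^{-0.56}$ for large $n$.
\end{proof}

\section{Prediction}
\label{pred}

Fix a finite set of sampling times in $[0,1)$ and a finite partition of $\R$ into intervals. For $i\in\Z$, let $Y_i$ list the intervals which contain $V_{i+s}$, as $s$ runs through the sampling times. Fix also $K\geq1$ and consider the word
$$
\cY:=(Y_0,\dots,Y_{m-1}),\qquad m:=\lfloor n/K\rfloor .
$$
The proof of the next lemma is in Appendix \ref{appA}.

\begin{lemma}\label{stable}
Outside a set of probability $O(1/n)$, the word $\cY$ is unchanged if we delete any atoms in $\Out\cup\Far$ and move $V$ and the coordinates of each remaining atom by at most $n^{-100}$.
\end{lemma}

Put
$$
u:=(\log n)^{1/4},\qquad\tau:=\lceil L^3\rceil .
$$
Then $e^{Cu^2}=n^{o(1)}$, while $e^{-cu^2}$ is smaller than every power of $1/L$. A line is called \emph{fast} if $|v|>2u$.

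Let $N(x)$ be the set of fast lines which do not meet the path over $(-\infty,0]$, and let $\pi x$ be the state $x$ without its atoms in $N(x)$. The $\sigma$-fields $\cF_t:=\sigma(\pi\circ S_t)$ increase with $t$. In passing from $\cF_0$ to $\cF_t$ one learns those atoms of $N(x)$ which collide during $[0,t]$.

We have $z\in N(x+z)$ if and only if $z\in N(x)$, and then $\pi(x+z)=\pi x$. So, by \eqref{mecke}, the atoms in $N(x)$ satisfy the Mecke formula conditionally on $\cF_0$. Hence, given $\cF_0$, they form a Poisson process on $N(x)$.

We write $\cL$ for a law and $\|\cdot\|$ for the total variation distance. For $0\leq s\leq2n$ let
$$
\Psi_s(x):=\cL(\cY\circ S_s\mid\cF_0).
$$
Then $t\mapsto\Psi_{s-t}(S_tx)$ is an $(\cF_t)$-martingale. For $s\geq\tau$ put
$$
e_s:=\EE\,\|\Psi_{s-\tau}(S_\tau x)-\Psi_s(x)\|^2 .
$$

\begin{proposition}\label{entropy}
If $n$ is large and $1/h$ is a positive integer, then
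$$
\sum_{s\in h\Z\cap[\tau,2n]}e_s\leq L^{10}/h .
$$
\end{proposition}

\begin{proof}
Let $H$ and $I$ denote entropy and mutual information. By Pinsker's inequality, $e_s\leq I(\cY;\cF_{\tau-s}\mid\cF_{-s})$. By the chain rule it suffices to prove
$$
I(\cY;\cF_0\mid\cF_{-2n})\leq L^6 .
$$
If $|Q_t|\leq\varphi(t)$ for all $t\leq0$, let $Z$ be the set of fast atoms in $\In$; otherwise let $Z$ be an independent copy of this set. By \eqref{miss}, $Z$ is independent of $\cF_0$. The information is therefore at most $H(\cY\mid\cF_{-2n},Z)$.

Suppose that $x$ is regular and that we know $\cF_{-2n}$, $Z$, and $Q_{-2n}$ up to $n^{-100}$. Then we know, with this precision, the lines at time $-2n$ of all atoms which were not fast at that time. Keep those whose approximate line lies in $\In$. By \eqref{miss} they have not collided, so they are lines of $\omega$. Together with $Z$ they account for all atoms of $x$ in $\In\cup\Mid$, except for some within distance 1 of $\Mid$.

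Outside a negligible set there are at most $L^5$ atoms of the latter kind. Their lines and $Q_{-2n}$ can be specified up to $n^{-100}$ with $O(L^5\log n)$ bits. By Lemma \ref{stable} we then know $\cY$, except with probability $O(1/n)$. Since $\cY$ takes $e^{O(n)}$ values, Fano's inequality gives the claim.
\end{proof}

It is convenient to have a version of $\Psi_s$ in which the hidden set of lines is deterministic. Let $\sF:=\{|v|>2u,\ qv<0\}$ and
$$
\Phi_s(x):=\cL\big(\cY\circ S_s\mid V\text{ and the atoms outside }\sF\cup\Out\big).
$$
Let $\Gamma$ be the set of states with $|Q_{-t}|\leq2ut$ for all $t\geq0$. This event does not depend on the atoms in $\sF$, and on it $N(x)=\sF$. By \eqref{miss}, the atoms in $\Out$ do not affect the future of a regular state. Hence, uniformly in $s$,
\begin{equation}\label{psiphi}
\EE\big(\|\Psi_s-\Phi_s\|\,;\,\Gamma\big)=O(n^{-\infty}).
\end{equation}

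\section{Local changes}
\label{loc}

With $c_0$ from Theorem \ref{persistence}, put
$$
\gamma:=\min\Big(\frac{c_0}{20},\frac1{100}\Big),\qquad\eps:=\frac1{\lceil n^\gamma\rceil},\qquad h:=\eps^2,\qquad k:=\Big\lceil\frac{10}\gamma\Big\rceil+1 .
$$
Notice that $k$ does not depend on $n$. A state is \emph{$R$-calm} if
\begin{itemize}
\item[(a)] the molecule and all atoms in $[-R,R]$ have speed at most $u$,
\item[(b)] each subinterval of $[-R,R]$ of length $4\eps$ contains at most $k$ atoms,
\item[(c)] the lines of the atoms in $[-R,R]$ do not meet the line of the molecule during $[0,h]$.
\end{itemize}
\emph{Calm} means $L^5$-calm. For $R\leq2L^{13}$, a state fails to be $R$-calm with probability $O(e^{-u^2/3})$. If $x$ is calm and regular, then $|V_t|\leq u$ for $|t|\leq\tau$ by Lemma \ref{speed}. Since $\varphi(t)\leq ut$ for $t\geq\tau$, both $x$ and $S_\tau x$ then belong to $\Gamma$.

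A point is \emph{clear} if its distance from every atom exceeds $\eps/(10k)$. For a line $\lambda=(y,W)$, the \emph{jump} $J_\lambda x$ is the state obtained by deleting the atoms between $0$ and $y$, placing the molecule at $y$ with velocity $W$, and recentring. The pair $(x,\lambda)$ is \emph{admissible} if $x$ and $J_\lambda x$ are calm, $y$ is clear, $\eps\leq|y|\leq3\eps$ and $|W|\leq u$.

\begin{lemma}\label{jump}
For $\tau\leq s\leq2n$ and $\eta\geq1/n$, the admissible pairs with $\|\Phi_s(x)-\Phi_s(J_\lambda x)\|>\eta$ have $\mu(dx)\,dy\,dW$-measure at most
$$
n^{o(1)}\eps^{-2}\eta^{-2}e_s+O(n^{-\infty}).
$$
\end{lemma}

\begin{proof}
We may assume that $x$ is regular and, by symmetry, that $y>0$. We first realize the jump by adding two atoms from $\sF$. Let
$$
U:=c_1u,\qquad U_1:=\alpha^k(1-\alpha)U-u,\qquad h_1:=h+\frac{4\eps}{U_1-u},
$$
where the constant $c_1$ is so large that $\alpha U_1>4u$ and $2uh_1<\eps/(10k)$ for large $n$. Since $y$ is clear, no line of $\omega$ meets $\lambda$ during $[0,h_1]$.

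Let $w_1$ be any line with velocity in $[U,2U]$ which meets the line of the molecule at a time in $(0,h)$. These lines have $\nu$-measure at least $hn^{-o(1)}$. By (c), the first collision is with $w_1$, and this atom leaves with velocity at most $2u-\alpha U<-2u$. After it, $V+u\geq(1-\alpha)U$.

The molecule now hits the atoms which started in $(0,y)$. There are at most $k$ of them, and each collision multiplies $V+u$ by at least $\alpha$. So the velocity of the molecule decreases but stays above $U_1$. Each of these atoms leaves faster than the molecule and is hit only once. The molecule reaches $\lambda$ before time $h_1$, moving on some line $\lambda^*$, and has hit no other atom.

Let $w_2:=(\lambda-\alpha\lambda^*)/(1-\alpha)$. This line passes through the intersection point of $\lambda$ and $\lambda^*$. Its velocity is below $-2u$ and is $O(u)$. Before the intersection it lies to the right of $\lambda$, while the molecule lies to the left. By \eqref{coll}, the collision with $w_2$ puts the molecule on $\lambda$, and the atom leaves with velocity above $U_1$.

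Put $x':=x+w_1+w_2$, and suppose that $x'$ and $J_\lambda x$ are regular. From time $h_1$ to time $\tau$ the molecule moves in $x'$ as it does in $J_\lambda x$, with speed at most $u$, and it catches none of the ejected atoms. Thus $S_\tau x'$ and $S_\tau J_\lambda x$ differ only by atoms in $\Out$. Since $w_1,w_2\in\sF$,
\begin{equation}\label{same}
\Phi_s(x')=\Phi_s(x),\qquad\Phi_{s-\tau}(S_\tau x')=\Phi_{s-\tau}(S_\tau J_\lambda x).
\end{equation}
Moreover, $x'$, $J_\lambda x$ and their images under $S_\tau$ all lie in $\Gamma$.

Let $B$ consist of the states which are not regular and of the states $\tilde x\in\Gamma\cap S_{-\tau}\Gamma$ with $\|\Phi_{s-\tau}(S_\tau\tilde x)-\Phi_s(\tilde x)\|>\eta/2$. By \eqref{psiphi},
$$
\mu(B)\leq16\eta^{-2}e_s+O(n^{-\infty}).
$$
If $\|\Phi_s(x)-\Phi_s(J_\lambda x)\|>\eta$, then by \eqref{same} either $J_\lambda x\in B$, or $x'\in B$ for almost every $w_1$.

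Deleting the atoms in a fixed interval of length at most $3\eps$ produces a law with density at most 2. Also, $dW$ is at most $n^{o(1)}$ times the law of $V$ on $[-u,u]$. So the pairs of the first kind have measure at most $n^{o(1)}\mu(B)$.

For fixed $x$ and $w_1$, the map $\lambda\mapsto w_2$ consists of at most $k+1$ homotheties with ratio $1/(1-\alpha)$. It sends $dy\,dW$ to a measure bounded by $n^{o(1)}\nu$. Further, $w_1$ and $w_2$ are the only fast atoms of $x'$ in $[-1,1]$. Integrating over $w_1$ and applying \eqref{mecke} twice, we see that the pairs of the second kind have measure at most $n^{o(1)}\mu(B)/h$.
\end{proof}

\begin{theorem}\label{local}
Let $\tau\leq s\leq2n$ and $L^8\leq R\leq L^{13}$. Let $\mathcal E(s,R)$ be the set of pairs $(x,z)$, $z=(q,v)$, such that $|q|\leq R$, the state $x+z$ is $2R$-calm, and $\|\Phi_s(x+z)-\Phi_s(x)\|>L^{-5}$. Then
\begin{equation}\label{local1}
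(\mu\otimes\nu)\big(\mathcal E(s,R)\big)\leq n^{7\gamma+o(1)}e_s+O(n^{-\infty}).
\end{equation}
If $V'$ is an independent copy of $V$, then
\begin{equation}\label{local2}
\EE\,\|\Phi_s(V,\omega)-\Phi_s(V',\omega)\|\leq n^{7\gamma+o(1)}e_s+o(1).
\end{equation}
\end{theorem}

\begin{proof}
Let $x+z$ be $2R$-calm and, say, $0<q\leq R$. For $1\leq j\leq R/(2\eps)+1$ choose $y_j$ uniformly among the points of $[2j\eps,(2j+1)\eps]$ which are clear for $x+z$. By (b), they fill at least half of this interval. Choose $W_j$ uniformly in $[-u,u]$, all choices being independent. Write $[j,\zeta]$ for the state with the atoms $\zeta$ and the molecule on the line $(y_j,W_j)$, and write $\zeta^j$ for $\zeta$ without its atoms in $(y_j,y_{j+1})$.

We connect both $x$ and $x+z$ to a common state by admissible jumps. First jump to $(y_1,W_1)$. If $q<y_1$, we are done. Otherwise the three jumps
$$
[j,\zeta]\longrightarrow[j+1,\zeta^j]\longrightarrow[j,\zeta^j]\longleftarrow[j+1,\zeta]
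$$
carry the molecule from $y_j$ to $y_{j+1}$ without changing the atoms. Repeat this until $y_j<q<y_{j+1}$. Then the jump $[j,\zeta]\to[j+1,\zeta^j]$ removes the difference between the two states.

We have used $O(R/\eps)$ jumps. If $(x,z)\in\mathcal E(s,R)$, one of them changes $\Phi_s$ by more than $\eta:=c\eps/(RL^5)$.

Consider a jump of given type and index, and the image of $\mu\otimes\nu$ and of the random choices under the map to its admissible pair. The pair involves at most three of the points $y_j$. At the cost of a factor 8, we may take these to be uniform and independent of $(x,z)$. By \eqref{mecke} and (b), inserting $z$ costs a factor at most $kR/\eps$. The deletions cost a factor at most 4, recentring costs nothing, and the velocities cost $n^{o(1)}$. The length of the jump has density at most $1/\eps$. So the image is bounded by $n^{o(1)}\eps^{-2}\mu(dx)\,dy\,dW$.

Summing the bound of Lemma \ref{jump} over the jumps, we obtain the factor
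$$
n^{o(1)}\,\eps^{-1}\cdot\eps^{-2}\cdot\eps^{-2}\eta^{-2}=n^{o(1)}\eps^{-7},
$$
which proves \eqref{local1}. With probability $1-o(1)$ both $(V,\omega)$ and $(V',\omega)$ are $2R$-calm, and then the first jump takes them to the same state. This gives \eqref{local2}.
\end{proof}

To apply Theorem \ref{local} just before a rare encounter, we need calm states in every short time interval.

\begin{lemma}\label{calm}
Let $R=L^8$. With probability $1-O(1/n)$, every interval of length $L^9$ in $[0,2n]$ contains a time $t\in h\Z$ such that $S_tx$ is $2R$-calm, even with $k-1$ in place of $k$.
\end{lemma}

\begin{proof}
It suffices to find such a time in $[0,L^9/2]$ with probability $1-O(n^{-2})$. We assume that $x$ is regular. By the choice of $k$, we may assume that (b) holds with $k-1$ at all points of $h\Z$ in this interval.

Only atoms which start in $[-L^{11},L^{11}]$ can come within distance $2R$ of the molecule. Call such an atom special if its initial speed exceeds $u/3$. Outside a negligible set there are at most $\log n$ special atoms. From (R2) we get:
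\begin{itemize}
\item[$(*)$] While the velocity of an atom stays above $u/3$, or stays below $-u/3$, the atom cannot be within $2R$ of the molecule at two times which differ by $R$ or more.
\end{itemize}
The velocity of an atom is monotone. Hence the times at which some special atom is within $2R$ and has speed above $u/3$ are covered by $2\log n$ intervals of length $R$. There is an interval $[t_0,t_0+5R]\subset[0,L^9/2]$ without such times.

During this interval the atoms colliding from the right have $v\geq-u/3$, and those colliding from the left have $v\leq u/3$. So each of the inequalities $V_t\geq-u/3$ and $V_t\leq u/3$ persists once it holds. By (R2), each holds at some time before $t_0+R$. After $t_0+R$, therefore, $|V_t|\leq u/3$, and atoms emerge from collisions with speed at most $u$.

Suppose that at a time in $[t_0+3R,t_0+5R]$ an atom within $2R$ has speed above $u$. It is not special, so it has collided, and its last collision took place before $t_0+R$. This contradicts $(*)$. Thus (a) holds throughout $[t_0+3R,t_0+5R]$.

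Take $t\in h\Z\cap[t_0+3R,t_0+4R]$. By (a) and (b), at most $k$ atoms collide during $[t,t+\eps/u]$. The molecule and these atoms form a billiard in a polyhedral cone. By a theorem of Sinai \cite{Sinai}, the number of reflections of such a billiard is bounded by a constant depending only on the cone, here on $k$ and $M$. Since $\eps/(uh)\to\infty$, one of the grid intervals of length $h$ is free of collisions, and at its left end (c) holds.
\end{proof}

\section{Slow atoms}
\label{slow}

By Proposition \ref{entropy} and averaging, we can choose an integer $T\in[n,2n]$ such that, with $t$ running through $h\Z$,
\begin{equation}\label{choice}
\sum_{0\leq t\leq\sqrt n}e_{T-t}\leq n^{-1/2+2\gamma+o(1)},\qquad\sum_{0\leq t\leq T-\tau}e_{T-t}\leq n^{2\gamma+o(1)}.
\end{equation}
For a line $z$, let $\sigma=\sigma(x,z)$ be the first positive time at which $z$ meets the path of $x$. The next result says that an additional atom is forgotten by time $T$, unless it is first met at about that time.

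\begin{proposition}\label{influence}
For measurable $\sS\subset\Mid\cap\{|v|\leq u\}$,
$$
\int_\sS\EE\,\|\Phi_T(x+z)-\Phi_T(x)\|\,\nu(dz)\leq\int_\sS\mu(T-\tau<\sigma\leq T+m)\,\nu(dz)+o(1).
$$
\end{proposition}

\begin{proof}
Recall that $\nu(\sS)\leq L^4$. The lines with $|q|\leq L^{13}$ contribute $o(1)$. This follows from \eqref{local1} with $R=L^{13}$ and from \eqref{choice}, because the pairs for which $x+z$ is not $2R$-calm have measure $o(1)$.

Consider the lines with $|q|>L^{13}$. They satisfy $|v|<2L^{-10}$. Discarding pairs of measure $o(1)$, we assume that $x$ and $x+z$ lie in $\Gamma$. By \eqref{psiphi} we may then replace $\Phi_T$ by $\Psi_T$.

For $t<\sigma$ we have $S_t(x+z)=S_tx+z_t$, where $z_t:=(z(t)-Q_t,v)$. Let $\theta$ be the first $t\in h\Z\cap[0,T-\tau]$ such that
$$
t<\sigma\quad\text{and}\quad\|\Psi_{T-t}(S_tx+z_t)-\Psi_{T-t}(S_tx)\|\leq2L^{-5},
$$
and let $\theta=\infty$ if there is none.

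Condition on $z$ and on the part of $x$ outside $\sF$. The systems $x$ and $x+z$ are then driven by the same Poisson process on $\sF$. In each of them $\cF_t$ records the atoms of this process which have collided by time $t$, and before $\sigma$ the two records coincide. Thus $\theta$ is a stopping time for both prediction martingales. Their terminal values are the point masses at the two words, and these agree if $\sigma>T+m$. By optional stopping,
$$
\|\Psi_T(x+z)-\Psi_T(x)\|\leq2L^{-5}+\mu(\theta=\infty,\ \sigma\leq T+m\mid\cF_0).
$$
It remains to show that the pairs with $\theta=\infty$ and $\sigma\leq T-\tau$ have measure $o(1)$.

For regular $x$ we have $\sigma>2L^9$. Take the time $t\in[\sigma-1-L^9,\sigma-1]$ given by Lemma \ref{calm}. By (R2), the atom $z_t$ is within $R=L^8$ of the molecule, and $S_tx+z_t$ is $2R$-calm. By \eqref{psiphi}, apart from a set of pairs of measure $o(1)$, there is therefore $t\in h\Z\cap[0,T-\tau]$ with
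\begin{equation}\label{bad}
t<\sigma\quad\text{and}\quad(S_tx,z_t)\in\mathcal E(T-t,R).
\end{equation}
For fixed $t$ the map $(x,z)\mapsto(S_tx,z_t)$ preserves $\mu\otimes\nu$. By \eqref{local1} and \eqref{choice}, the times $t\leq\sqrt n$ contribute at most $n^{-1/2+9\gamma+o(1)}=o(1)$.

Let $t>\sqrt n$. As $z\in\Mid$, condition \eqref{bad} gives
$$
|v|t\leq|q|+|Q_t|+R\leq L^3(1+|v|^{-1})+\varphi(t)+R,
$$
so that $|v|\leq L^2/\sqrt t$. Hence $z_t$ lies in a fixed set of $\nu$-measure at most $4L^{10}/\sqrt t$. Fix the value of $z_t$ in this set. The path of $S_tx$ over $[-t,0]$ does not meet $z_t$. So $S_tx$, with its velocities reversed and reflected if necessary, lies in $P_t$.

The corresponding section of $\mathcal E(T-t,R)$ does not depend on the atoms in $\Out\cap\{|q|>L^9\}$, and reversal exchanges $\Out$ and $\In$. By Theorem \ref{persistence}, the pairs satisfying \eqref{bad} have measure at most
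$$
t^{-c_0}\,(\mu\otimes\nu)\big(\mathcal E(T-t,R)\big)+CL^{10}\,t^{-1.05}.
$$
The sum over $t\in h\Z$ with $t>\sqrt n$ is at most
$$
n^{-c_0/2+9\gamma+o(1)}+n^{2\gamma-0.025+o(1)},
$$
which tends to 0 by the choice of $\gamma$.
\end{proof}

For random elements $X$ and $X'$ put $\beta(X,X'):=\EE\,\|\cL(X'\mid X)-\cL(X')\|$. This is the total variation distance between their joint law and the product of their laws.

\begin{theorem}\label{memory}
There is a constant $C$, depending only on $M$, such that for every $K\geq1$ and all large $n$
$$
\beta\big((V_t)_{t\leq0},\,(Y_T,\dots,Y_{T+m-1})\big)\leq CK^{-1/4},
$$
where $m=\lfloor n/K\rfloor$ and $T\in[n,2n]$ is as in \eqref{choice}.
\end{theorem}

\begin{proof}
Let $a:=K^{1/8}$ and
$$
\sH:=\{qv<0,\ |v|\geq a/\sqrt n,\ |q|\geq n|v|/4\},\qquad\sS:=\big(\Mid\cap\{|v|\leq u\}\big)\setminus\sH .
$$
A line of $\sH$ meets the past path only if $|Q_{-t}|\geq a(t+n/4)/\sqrt n$ for some $t\geq0$. By \eqref{moment} and a dyadic decomposition, this has probability at most $Ca^{-2}$. With probability $1-o(1)$ there are no atoms in $\Mid\cap\{|v|>u\}$.

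Let $X$ consist of $V$ and the atoms in $\sS$. By \eqref{miss}, outside a set of probability $Ca^{-2}+o(1)$, the past is a function of $X$ and the atoms in $\Out\cup\Far$, while $\cY\circ S_T$ is a function of $X$ and the atoms in $\In\cup\sH$. These sets of lines are disjoint. With $G(X):=\cL(\cY\circ S_T\mid X)=\EE(\Phi_T\mid X)$, it follows that
$$
\beta\big((V_t)_{t\leq0},\cY\circ S_T\big)\leq\EE\,\|G(X)-\EE G(X)\|+Ca^{-2}+o(1).
$$

We pass from $X$ to an independent copy as follows. First resample $V$. Then give all atoms of the two copies independent uniform marks, and delete the old atoms and insert the new ones in the order of their marks. At each value of the mark the configuration is Poisson. By \eqref{mecke}, Jensen's inequality, \eqref{local2} and Proposition \ref{influence},
$$
\EE\,\|G(X)-\EE G(X)\|\leq2\int_\sS\mu(T-\tau<\sigma\leq T+m)\,\nu(dz)+o(1).
$$

If $T-\tau<\sigma\leq T+m$, then $q$ lies in the range of $Q_t-vt$ over $[T-\tau,T+m]$. By \eqref{moment}, the lines with $|v|<a/\sqrt n$ therefore contribute at most
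$$
C\frac a{\sqrt n}\Big(\sqrt m+\frac{am}{\sqrt n}\Big)\leq Ca^2K^{-1/2}.
$$
Any other line of $\sS$ satisfies $|z(t)|\geq n|v|/4$ for $t\geq n/2$. Let $Q^*:=\max_{[0,3n]}|Q|$. If such a line is met during $[T-\tau,T+m]$, then $|v|\leq4Q^*/n$, $|q|\leq13Q^*$ and $Q^*\geq a\sqrt n/4$. These lines contribute at most
$$
C\,\EE\big((Q^*)^2/n\,;\,Q^*\geq a\sqrt n/4\big)\leq Ca^{-2}.
$$
Since $a^{-2}=a^2K^{-1/2}=K^{-1/4}$, the proof is complete.
\end{proof}

\section{Bernoulli property}
\label{bern}

We use three results of Ornstein \cite{Ornstein}. A finite-valued stationary sequence which is very weak Bernoulli generates a Bernoulli shift. A transformation generated by an increasing sequence of Bernoulli factors is a Bernoulli shift, possibly of infinite entropy. If the time-one map of a flow is a Bernoulli shift, then so is the time-$t$ map for every $t\neq0$, and the flow is called a Bernoulli flow.

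\begin{theorem}\label{main}
For every $M>1$, the equilibrium dynamics $(S_t,\mu)$ of the Rayleigh gas on the line, seen from the molecule, is a Bernoulli flow.
\end{theorem}

\begin{proof}
In Theorem \ref{memory} we have $m\leq T\leq4Km$ for large $n$, and $K$ is arbitrary. By Theorem \ref{criterion} in Appendix \ref{appB}, the sequence $(Y_i)$ is very weak Bernoulli, for every choice of the sampling times and of the partition. Refining both dyadically, we obtain an increasing sequence of Bernoulli factors of $S_1$ which generates the $\sigma$-field of $(V_t)_{t\in\R}$.

This is the whole $\sigma$-field. Indeed, $Q_t=o(|t|)$ almost surely by Lemma \ref{regular}, so every line of $\omega$ meets the path. Hence $\omega$ consists of two kinds of lines: the incoming lines of collisions at times $t>0$ which do not meet the path over $[0,t)$, and the outgoing lines of collisions at times $t<0$ which do not meet it over $(t,0]$. Both are determined by the path.
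\end{proof}

\begin{remark}
In particular, the flow is ergodic, mixing of all orders and has the Kolmogorov property.
\end{remark}

\begin{remark}
The assumption $M>1$ is used in Lemma \ref{speed} and in the construction of the jump in Lemma \ref{jump}. Our argument does not cover $M\leq1$. Nor does it give a limit theorem for $Q_t$, which is a separate question.
\end{remark}

\begin{appendices}

\section{Proof of Lemma \ref{stable}}
\label{appA}

We may assume that $x$ is regular and that at most $n^2$ atoms collide during $[0,m]$. By \eqref{miss}, the deletions have no effect. Put $d:=n^{-10}$. Outside a set of probability $O(1/n)$ the following hold.
\begin{itemize}
\item[(i)] At each collision during $[0,m]$ the relative speed exceeds $d$, and all other atoms are farther than $d$ from the molecule.
\item[(ii)] At the times $0$ and $m$, and at all sampling times in between, no atom is within $d$ of the molecule and $V_t$ is farther than $d$ from the endpoints of the partition.
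\end{itemize}
Statement (ii) follows from stationarity. If (i) fails, then at the preceding point of $n^{-12}\Z$ there are two atoms within $2d$ of the molecule, or one such atom with relative speed at most $d$. This has probability $O(n^{13}d^2)$.

Let $t_1<t_2<\dots$ be the collision times. Consecutive collisions involve different atoms. So, by (i) and (ii), the times $t_i$ are at least $n^{-11}$ apart from each other and from the sampling times.

Suppose that the first $i$ collisions of the perturbed system involve the same atoms as in $x$, and occur within $n^{-85}$ of the same times. The map \eqref{coll} is linear and preserves $M|\lambda|^2+|z|^2$. Hence corresponding lines of the two systems differ by at most $n^{-98}$, and their values on $[0,m]$ by at most $n^{-96}$.

By (i), the perturbed lines of the molecule and of the next partner meet within $n^{-85}$ of $t_{i+1}$. The atom which has just collided is receding. For any other atom, the unperturbed distance from the molecule is affine on $[t_i,t_{i+1}]$ and exceeds $d$ at both ends, so this atom cannot intervene. The first and the last time interval are treated in the same way, using (ii).

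By induction the two systems have the same sequence of collisions, and their velocities at the sampling times differ by at most $n^{-98}$. By (ii), the words agree.\hfill$\square$

\section{Bernoulli criterion for stationary sequences}
\label{appB}

In this appendix $(Y_i)_{i\in\Z}$ is any stationary sequence with finitely many values. Let $P_N$ be the law of $(Y_0,\dots,Y_{N-1})$ and $\mathsf h:=\lim H(P_N)/N$. For laws on words of length $N$, let $\bar d$ be the least expected proportion of differing letters under a coupling. The sequence is \emph{very weak Bernoulli} if
$$
\EE\,\bar d\big(\cL(Y_0,\dots,Y_{N-1}\mid Y_i,\,i<0),\,P_N\big)\to0\quad\text{as }N\to\infty .
$$

\begin{theorem}\label{criterion}
Suppose that for every $\delta>0$ there is $K$ such that, for infinitely many $m$, some integer $T\in[m,Km]$ satisfies
$$
\beta\big((Y_i)_{i<0},\,(Y_T,\dots,Y_{T+m-1})\big)\leq\delta .
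$$
Then the sequence is very weak Bernoulli.
\end{theorem}

\begin{proof}
Let $\mathcal A_N(\theta)$ be the class of random laws $\rho$ on words of length $N$ with
$$
\EE\rho=P_N,\qquad\EE H(\rho)\geq H(P_N)-\theta N .
$$
The second condition says that the mean relative entropy of $\rho$ with respect to $P_N$ is at most $\theta N$. Let $\Delta_N(\theta)$ be the supremum of $\EE\,\bar d(\rho,\rho')$ over all pairs $\rho,\rho'\in\mathcal A_N(\theta)$ defined on a common probability space, and put
$$
\Delta:=\lim_{\theta\downarrow0}\ \limsup_{N\to\infty}\Delta_N(\theta).
$$
The conditional law given the past has mean entropy $N\mathsf h$, so it lies in $\mathcal A_N(\theta)$ for large $N$. It is therefore enough to prove that $\Delta=0$.

Fix $\delta,\theta>0$. Take $m$ and $T$ from the hypothesis, put $p:=T+m$, and let $m$ be so large that
\begin{equation}\label{excess}
H(P_T)+H(P_m)-p\,\mathsf h\leq\theta T/2 .
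\end{equation}
Cut a word of length $N$ into pieces $G_1,B_1,\dots,G_r,B_r$, of lengths $T$ and $m$ alternately, and a remainder shorter than $p$. Given $\rho,\rho'\in\mathcal A_N(\theta')$, we first couple the pieces $B_i$ and then the pieces $G_i$.

Under the stationary law, successive maximal couplings produce independent words $B_i'$ with law $P_m$ such that $B'_i\neq B_i$ with probability at most $\delta$. Apply to $\rho$ the kernel which gives $(B'_i)$ from the word of length $N$. The resulting law has mean relative entropy at most $\theta'N$ with respect to $P_m^{\otimes r}$.

By Marton's inequality \cite{Marton}, a law with relative entropy $D$ with respect to a product of $r$ factors can be coupled with it so that the expected proportion of differing factors is at most $\sqrt{D/(2r)}$. Hence the pieces $B_i$ under $\rho$ and under $\rho'$ can be coupled so that, on average, a proportion at most $2\delta+2\sqrt{\theta'p}$ of them differ.

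Next couple $G_1,\dots,G_r$ in turn, each time optimally. Let $\rho_i$ be the conditional law of $G_i$ under $\rho$, given all the $B_j$ and $G_1,\dots,G_{i-1}$, and define $\rho'_i$ similarly. Then $\EE\rho_i=P_T$. By the chain rule and the concavity of entropy,
$$
\frac1r\sum_{i=1}^r\EE H(\rho_i)\geq\frac{\EE H(\rho)-O(p)}r-H(P_m)\geq p\,\mathsf h-H(P_m)-2p\theta'-O(p/r).
$$
By \eqref{excess}, this is at least $H(P_T)-\theta T$ for small $\theta'$ and large $N$. So, with $i$ chosen uniformly at random, $\rho_i$ and $\rho_i'$ belong to $\mathcal A_T(\theta)$. The expected proportion of differing letters in the pieces $G_i$ is then at most $\Delta_T(\theta)$.

Letting $N\to\infty$ and then $\theta'\downarrow0$, we obtain $p\Delta\leq T\Delta_T(\theta)+2\delta m$. Hence
$$
\Delta-2\delta\leq K\big(\Delta_T(\theta)-\Delta\big)^+ .
$$
Now let $m\to\infty$ and then $\theta\downarrow0$, with $K$ fixed. The right hand side tends to 0, so $\Delta\leq2\delta$. As $\delta$ is arbitrary, $\Delta=0$.
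\end{proof}

\end{appendices}

\end{document}
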